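\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{chngcntr,enumitem,caption,pifont}
\usepackage[dvipsnames]{xcolor}
\usepackage{tikz-cd}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Geo}{\mathrm{Geo}}
\newcommand{\SLex}{\mathrm{ShortLex}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\cmark}{\ding{51}}
\newcommand{\xmark}{\ding{55}}

\title{Dead ends along loops and groups with finitely many cone types}
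\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study groups with finitely many cone types, that is, groups whose geodesic words form a regular language for some finite generating set. We prove that these groups are finitely presented and minimally almost convex, that their filling length is linear, and that their Dehn function is at most $n^{O(\log n)}$. Groups with a regular language of shortlex representatives are shown to be finitely presented too, again with linear filling length. No fellow traveller property is assumed. The proofs rest on a bound for the number of dead ends that a single path can present to different observers. It follows that wreath products with infinite base group, lattices in Sol, $\mathrm{SL}_3(\Z)$ and $\mathrm{Out}(F_n)$ for $n\ge3$ have infinitely many cone types with respect to every finite generating set.
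\end{abstract}

Let $G$ be a group with a finite symmetric generating set $S$. A word over $S$ is \emph{geodesic} if no shorter word represents the same element. Cannon \cite{Cannon} attached to each $g\in G$ its \emph{cone type}: the set of words which, appended to a geodesic for $g$, give a geodesic again. There are finitely many cone types exactly when the language
\[ \Geo(G,S)=\{w\in S^* : w\text{ is geodesic}\} \]
is regular. We will also consider the sublanguage $\SLex(G,S)$, obtained by ordering $S$ and keeping the lexicographically first geodesic for each element.

\bigbreak

An automaton for $\Geo(G,S)$ tells which words can be shortened. It does not tell how to shorten them, nor which geodesics share their endpoints. It is therefore unclear whether its existence constrains the relations of $G$, or even makes the word problem solvable.

The usual way to obtain both an automaton and control on relations is the \emph{falsification by fellow traveller property} (FFTP). It requires that every non-geodesic path stay uniformly close to some shorter path with the same endpoints.

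\begin{thm*}[Neumann--Shapiro \cite{NS}, Elder \cite{Elder02}]
If $(G,S)$ has the FFTP, then it has finitely many cone types and is almost convex. Moreover $G$ is finitely presented, with at most quadratic Dehn function.
\end{thm*}

\noindent The shortlex counterpart is recent:

\begin{thm*}[Asencio-Mart\'in--L\'opez-Larios \cite{AL}]
If $(G,S)$ has the FFTP, then $\SLex(G,S)$ is regular.
\end{thm*}

\noindent However, Elder \cite{Elder05} found a pair $(G,S)$ with finitely many cone types and without the FFTP. Shortcuts may thus be far from the paths they shorten, and the proofs of the conclusions above no longer apply. This leaves a basic question: \emph{is every group with finitely many cone types finitely presented?} Natural candidates for a counterexample are the lamplighter groups. Cleary, Elder and Taback \cite{CET} ruled them out for specific generating sets, and showed that their geodesics can form a context-free language. To our knowledge the question has remained open, as has its analogue for $\SLex(G,S)$. We answer both positively.

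\begin{center}
\begin{tikzcd}[column sep=small]
\text{almost convex}\arrow{d} & \text{FFTP}\arrow{l}\arrow{d}\arrow{r} & \SLex\text{ regular}\arrow[red]{d}\\
\text{minimally almost convex}\arrow{dr} & \Geo\text{ regular}\arrow[red]{l}\arrow[red]{d}\arrow[red]{r} & \text{linear filling length}\arrow{dl}\\
& \text{finitely presented} &
\end{tikzcd}
\captionof{figure}{Implications for a pair $(G,S)$. Red arrows are proved below.}
\end{center}

\begin{center}
\begin{tabular}{l|c|c|c}
& Finitely presented & Dehn function & Minimally almost convex\\ \hline
FFTP & \cmark & $O(n^2)$ & \cmark\\
$\Geo$ regular & {\color{red}\cmark} & {\color{red}$n^{O(\log n)}$} & {\color{red}\cmark}\\
$\SLex$ regular & {\color{red}\cmark} & {\color{red}$2^{O(n)}$} & ?\\
$\Geo$ context-free & \xmark & -- & \xmark
\end{tabular}
\captionof{table}{What each hypothesis implies. Entries in red are new.}
\end{center}

Our argument resembles an idea of Bagnoud and Bodart \cite{BB}. They observed that an automaton forces geodesics to be extendable, and that this is incompatible with deep dead ends or saddle elements. Their obstruction requires finding such elements in the group, which is usually done one generating set at a time.

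We use dead ends of a \emph{path} instead. An observer placed on a path sees it as a geodesic up to some point, and no further. A closed path has such a dead end for every observer, so nothing has to be found. On the other hand, an automaton limits the number of these points. In the next statement, $h$ is any bound on the number of terms in a chain of nested cone types, for instance the total number of cone types.

\begin{thm}[Theorem \ref{thm:deadends}]
The observers who can see past a given point of a path see at most $h$ different dead ends.
\end{thm}

\noindent On a long loop, two observers who are far apart must then see the same dead end. Neither sees beyond their antipode, so one of them stops well before it, and the loop has a shortcut. This gives

\begin{thm}[Theorem \ref{thm:fp}]
If $(G,S)$ has finitely many cone types, then $G$ is presented by its relations of length at most $2h-1$. If $\SLex(G,S)$ is regular, then $G$ is finitely presented as well.
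\end{thm}

\noindent The bound $2h-1$ is optimal. Moreover the shortcut appears at a definitely smaller scale than the loop, which leads to quantitative results.

\begin{thm}[Theorems \ref{thm:FL}, \ref{thm:Dehn} and \ref{thm:MAC}]
If $(G,S)$ has finitely many cone types, then it is minimally almost convex, the filling length of $G$ is linear, and its Dehn function is at most $n^{O(h\log n)}$. The filling length is also linear whenever $\SLex(G,S)$ is regular.
\end{thm}

\noindent Being finitely presented and the growth type of the Dehn function do not depend on $S$. Hence we get obstructions that are valid for all generating sets at once.

\begin{thm}[Corollaries \ref{co:notfp} and \ref{co:exp}]
The following groups have infinitely many cone types for every finite generating set: finitely generated wreath products $L\wr Q$ with $L$ non-trivial and $Q$ infinite, the groups $\mathrm{BS}(p,q)$ with $\abs p\ne\abs q$, lattices in $\mathrm{Sol}$, the group $\mathrm{SL}_3(\Z)$, and the groups $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ with $n\ge3$.
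\end{thm}

\noindent This should be compared with \cite{CET,BB} for lamplighter groups and with \cite{Groves} for $\mathrm{BS}(1,q)$. Those papers exclude more general languages of geodesics, but only for particular generating sets.

\bigbreak

\textbf{Credits.} We use the known principle that a group is finitely presented once all its long loops have shortcuts; see Hoda \cite{Hoda}, and Kapovich \cite{Kapovich} for minimal almost convexity. Counting the cones with a common apex was used by Lang \cite{Lang} to bound the dimension of injective hulls, under a stability assumption on geodesics that we do not make.

\counterwithin{thm}{section}

\section{Cones and regular languages}

In this section we set up a framework covering both $\Geo$ and $\SLex$. Throughout, $G$ is a non-trivial group and $S\subset G\setminus\{e\}$ is a finite symmetric generating set. A word $w\in S^*$ has length $\abs w$ and represents an element $\bar w\in G$, whose word length is $\norm{\bar w}$. We call $w$ a \emph{relation} if $\bar w=e$. For $w=s_1\ldots s_n$ we write
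\[ w^{-1}=s_n^{-1}\ldots s_1^{-1}\qquad\text{and}\qquad w[i,j]=s_{i+1}\ldots s_j\quad(0\le i\le j\le n). \]
The words $w[i,j]$ are the \emph{factors} of $w$.

\begin{defn}[Cones and height]
A non-empty language $\Lc\subset S^*$ is \emph{factorial} if it contains all factors of its elements. The \emph{cone} of $u\in\Lc$ is
\[ \Cone(u)=\{v\in S^* : uv\in\Lc\}. \]
The \emph{height} of $\Lc$ is the supremum of the number of terms in a strictly increasing sequence of cones.
\end{defn}

By the Myhill--Nerode theorem, $\Lc$ is regular if and only if it has finitely many cones. In that case its height is at most the number of cones. Finite height is all that we will use.

\begin{lem}\label{lem:suffix}
Let $\Lc$ be factorial and $u\in\Lc$. If $u'$ is a suffix of $u$, then $\Cone(u)\subseteq\Cone(u')$.
\end{lem}
\begin{proof}
If $uv\in\Lc$, then its factor $u'v$ belongs to $\Lc$.
\end{proof}

\begin{defn}[Length orders]
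A \emph{length order} is a strict partial order $\prec$ on $S^*$ such that
\begin{itemize}[leftmargin=8mm]
\item $\abs u<\abs v$ implies $u\prec v$;
\item $u\prec v$ implies $puq\prec pvq$ for all $p,q\in S^*$.
\end{itemize}
We let $\Min_\prec$ be the set of words $u$ for which there is no $u'\prec u$ with $\bar u'=\bar u$.
\end{defn}

Note that $u\prec v$ forces $\abs u\le\abs v$. Each word thus has finitely many predecessors, and we may argue by induction along $\prec$. Comparing words by length alone gives $\Min_\prec=\Geo(G,S)$, and the cones of this language are the cone types of $(G,S)$. Breaking ties lexicographically gives $\Min_\prec=\SLex(G,S)$.

\begin{lem}
For every length order, $\Min_\prec$ is factorial and consists of geodesics.
\end{lem}
\begin{proof}
The empty word belongs to $\Min_\prec$. If $u'\prec u$ and $\bar u'=\bar u$, then $pu'q\prec puq$ and these two words represent the same element. So a word with a factor outside $\Min_\prec$ lies outside $\Min_\prec$. The second claim follows from the first axiom.
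\end{proof}

\begin{rmk}
The height may be much smaller than the number of cones. With its standard generators, $\Z^d$ has $3^d$ cone types, while $\Geo$ has height $d+1$.
\end{rmk}

\section{Dead ends along a word}

A dead end of $(G,S)$ is an element at which no geodesic can be continued. We consider the weaker notion in which only one continuation is tried.

\begin{defn}
Let $\Lc$ be a factorial language and $w$ a word of length $n$. For $0\le i\le n$, the \emph{dead end of $w$ seen from $i$} is
\[ d(i)=\max\{j\ge i : w[i,j]\in\Lc\}. \]
\end{defn}

As $\Lc$ is factorial, we have $w[i,j]\in\Lc$ for all $i\le j\le d(i)$. The function $d$ is non-decreasing. Indeed, let $i\le i'$. If $i'\le d(i)$, then $w[i',d(i)]$ is a factor of $w[i,d(i)]$, so $d(i')\ge d(i)$. Otherwise $d(i')\ge i'>d(i)$.

\begin{thm}[Few dead ends]\label{thm:deadends}
Let $\Lc$ be a factorial language of height at most $h$. Let $w$ be a word and $0\le t\le\abs w$. Then $d$ takes at most $h$ values on the set
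\[ I_t=\{i : i\le t\le d(i)\}. \]
\end{thm}
\begin{proof}
For $i\in I_t$, the word $w[i,t]$ belongs to $\Lc$. Let $C_i$ be its cone. By Lemma \ref{lem:suffix} the cones $C_i$ increase with $i$, so at most $h$ of them are distinct. Moreover
\[ d(i)=\max\{j\ge t : w[t,j]\in C_i\}, \]
so $d(i)$ only depends on $C_i$.
\end{proof}

Two observers with the same dead end produce a long factor in $\Lc$. This plays the role of the pumping lemma of \cite{BB}, with the advantage that the longer word is still a factor of $w$.

\begin{co}\label{co:pump}
Let $\Lc$ be a factorial language of height at most $h$, let $\ell\ge0$ be an integer, and let $w$ be a word with $\abs w\ge2\ell$. If all factors of $w$ of length at most $\ell$ belong to $\Lc$, then some factor of $w$ of length $\ell+\floor{\ell/h}$ belongs to $\Lc$.
\end{co}
\begin{proof}
Let $\delta=\floor{\ell/h}$. For $0\le j\le h$ we have $j\delta\le\ell$ and $j\delta+\ell\le\abs w$. The hypothesis gives
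\[ d(j\delta)\ge j\delta+\ell\ge\ell, \]
so $j\delta\in I_\ell$. By Theorem \ref{thm:deadends}, the non-decreasing sequence $d(0),d(\delta),\ldots,d(h\delta)$ takes at most $h$ values. It has $h+1$ terms, so for some $j<h$ we have
\[ d(j\delta)=d\big((j+1)\delta\big)\ge(j+1)\delta+\ell. \]
Therefore $w[j\delta,\,j\delta+\ell+\delta]\in\Lc$.
\end{proof}

On a loop, dead ends occur at the antipode at the latest. We obtain our main tool.

\begin{co}\label{co:loop}
Let $\Lc$ be a factorial language of geodesics of height at most $h$, and let $w$ be a relation of length $n$. If $\ell$ is an integer such that
\[ 0\le\ell\le\frac n2<\ell+\floor{\frac\ell h}, \]
then $w$ has a factor of length at most $\ell$ that does not belong to $\Lc$.
\end{co}
\begin{proof}
Otherwise Corollary \ref{co:pump} gives a decomposition $w=puq$ with $u$ geodesic and $\abs u>n/2$. But $u$ represents the same element as $p^{-1}q^{-1}$, which has length $n-\abs u<\abs u$.
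\end{proof}

\section{Finite presentations}

Fix $k\ge2$. A \emph{$k$-move} on a word consists in inserting or deleting a factor which is a relation of length at most $k$. A relation is \emph{$k$-trivial} if some sequence of $k$-moves turns it into the empty word. Thus $G$ is presented by its relations of length at most $k$ if and only if every relation is $k$-trivial. There are finitely many relations of length at most $k$, so $G$ is then finitely presented.

All our arguments use the following substitution. Suppose that $\bar u=\bar u'$ and that $uu'^{-1}$ is $k$-trivial. Then we can transform
\begin{equation}\label{eq:subst}
p\,u\,q\ \longrightarrow\ p\,(uu'^{-1})\,u'\,q\ \longrightarrow\ p\,u'\,q
\end{equation}
by $k$-moves. The first arrow consists of $\abs{u'}$ insertions of words $s^{-1}s$, and the second erases $uu'^{-1}$.

\begin{thm}\label{thm:fp}
Let $G$ be a group and $S$ a finite symmetric generating set.
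\begin{enumerate}[leftmargin=8mm,label={\normalfont(\alph*)}]
\item If $\Geo(G,S)$ has height at most $h$, then $G$ is presented by its relations of length at most $2h-1$.
\item If $\Min_\prec$ has height at most $h$ for some length order $\prec$, then $G$ is presented by its relations of length at most $4h$.
\end{enumerate}
In particular, $G$ is finitely presented as soon as $\Geo(G,S)$ or $\SLex(G,S)$ is regular.
\end{thm}
\begin{proof}
(a) For $s\in S$, the word $s^{-1}$ lies in the cone of the empty word but not in the cone of $s$. So $h\ge2$, and $k=2h-1$ is at least $2$. We prove by induction on $n$ that each relation $w$ of length $n$ is $k$-trivial. This is clear for $n\le k$.

Suppose $n\ge2h$ and let $\ell=\floor{n/2}$. Then $\ell\ge h$, so $\ell+\floor{\ell/h}\ge\ell+1>n/2$. By Corollary \ref{co:loop} we can write $w=puq$, where $u$ is not geodesic and $\abs u\le n/2$. Let $u'$ be a geodesic for $\bar u$. As $\abs{u'}<\abs u$, the relations $uu'^{-1}$ and $pu'q$ both have length less than $n$. They are $k$-trivial by induction, hence so is $w$ by \eqref{eq:subst}.

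\medbreak

(b) Let $k=4h$. This time we argue by induction along $\prec$. Let $w$ be a relation of length $n\ge4h+1$, and let $\ell$ be the largest integer with $2\ell<n$. Then $\ell\ge2h$, so
\[ \ell+\floor{\ell/h}\ge\ell+2>n/2. \]
By Corollary \ref{co:loop} we can write $w=puq$ with $u\notin\Min_\prec$ and $\abs u\le\ell$. Take $u'\prec u$ with $\bar u'=\bar u$. The relation $uu'^{-1}$ has length at most $2\ell<n$, so $uu'^{-1}\prec w$. We also have $pu'q\prec w$. Both are $k$-trivial by induction, and we conclude by \eqref{eq:subst}.
\end{proof}

\begin{rmk}
The bound in (a) is attained. Take $G=\Z/(2m+1)\Z$ with $m\ge1$ and $S=\{a,a^{-1}\}$. The geodesics are the words $a^{\pm i}$ with $i\le m$. A longest chain of cones is given by the words $a^m,\ldots,a$ and the empty word, so the height is $h=m+1$. The relation $a^{2m+1}$ has length $2h-1$, and is not a consequence of shorter ones.
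\end{rmk}

\begin{rmk}
The proof of (a) shows that isometrically embedded cycles in the Cayley graph have length at most $2h-1$. Cayley graphs with finitely many cone types are therefore \emph{shortcut} in the sense of Hoda \cite{Hoda}.
\end{rmk}

\begin{co}
For all $m$ and $h$, there are up to isomorphism only finitely many pairs $(G,S)$ with $\abs S\le m$ and at most $h$ cone types.
\end{co}
\begin{proof}
By Theorem \ref{thm:fp}(a), such a pair is determined by a set of words of length at most $2h-1$ over an alphabet with at most $m$ letters.
\end{proof}

\section{Filling loops}

So far we have only used that long loops have shortcuts. We now use that these shortcuts are small. In this section, $h$ is a bound on the height of the language under consideration, and we set
\[ k=8h+8,\qquad\theta=1-\frac1{2h+2}. \]

\subsection{Reducing the scale}

\begin{lem}\label{lem:scale}
Let $\Lc$ be a factorial language of geodesics of height at most $h$. Every relation of length $n\ge k$ has a factor $u\notin\Lc$ with $2\abs u\le\theta n$.
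\end{lem}
\begin{proof}
Let $\ell=\floor{\frac{hn}{2h+2}}+2$. On the one hand $\ell>\frac{hn}{2h+2}+1$, so
\[ \ell+\floor{\frac\ell h}>\frac{h+1}h\,\ell-1>\frac n2+\frac{h+1}h-1>\frac n2. \]
On the other hand $n\ge k$ means $4\le\frac n{2h+2}$, so
\[ 2\ell\le\frac{hn}{h+1}+4\le\frac{(2h+1)\,n}{2h+2}=\theta n. \]
In particular $\ell\le n/2$, and Corollary \ref{co:loop} applies.
\end{proof}

\subsection{Filling length and area}

Consider the sequences of $k$-moves from a relation $w$ to the empty word. The \emph{filling length} of $w$ is the least $N$ such that one of these sequences only involves words of length at most $N$; see \cite{GR}. The \emph{area} of $w$ is at most the number of moves in any of these sequences. Taking the maximum over relations of length at most $n$ gives the filling length function and the Dehn function. Up to the usual equivalence, neither depends on the finite presentation.

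\begin{thm}\label{thm:FL}
Suppose that $\Min_\prec$ has height at most $h$ for some length order $\prec$. Then every relation $w$ has filling length at most $(2h+2)\abs w$.
\end{thm}
\begin{proof}
We argue by induction along $\prec$. Let $n=\abs w$. If $n\le k$, a single move erases $w$. Otherwise Lemma \ref{lem:scale} gives $w=puq$ with $u\notin\Min_\prec$ and $2\abs u\le\theta n$. Take $u'\prec u$ with $\bar u'=\bar u$.

The relation $uu'^{-1}$ has length at most $\theta n<n$. By induction, it can be erased through words of length at most $(2h+2)\theta n=(2h+1)n$. Every word occurring in \eqref{eq:subst} then has length at most
\[ \abs{pu'q}+(2h+1)n\le(2h+2)n. \]
Finally $pu'q\prec w$, so by induction $pu'q$ can be erased within the same bound.
\end{proof}

\begin{co}
If $\Geo(G,S)$ or $\SLex(G,S)$ is regular, then the word problem of $G$ is solvable in non-deterministic linear space, and the Dehn function of $G$ is at most exponential.
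\end{co}
\begin{proof}
To certify that a word of length $n$ is a relation, guess a sequence of $k$-moves among words of length at most $(2h+2)n$. There are $2^{O(n)}$ such words, and a shortest sequence visits each of them at most once.
\end{proof}

For the language of all geodesics, each substitution strictly shortens the loop. This gives a much better bound.

\begin{thm}\label{thm:Dehn}
Suppose that $\Geo(G,S)$ has height at most $h$. Then every relation of length $n\ge1$ can be erased in at most
\[ (3n)^{(2h+2)\ln n+2} \]
$k$-moves. In particular the Dehn function of $G$ is at most $n^{O(h\log n)}$.
\end{thm}
\begin{proof}
For real $x\ge1$, let $A(x)$ be the least number of $k$-moves that suffices to erase each relation of length at most $x$. It is finite by Theorem \ref{thm:fp}, and $A(x)\le1$ for $x\le k$.

Let $w$ be a relation with $k<\abs w\le x$. By Lemma \ref{lem:scale} we have $w=puq$, where $u$ is not geodesic and $2\abs u\le\theta x$. Let $u'$ be a geodesic for $\bar u$. The substitution \eqref{eq:subst} takes at most $x+A(\theta x)$ moves, and produces a strictly shorter relation. After at most $x$ substitutions we reach a relation of length at most $k$. Hence
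\[ A(x)\le x\big(x+A(\theta x)\big)+1\qquad\text{for all }x>k. \]

We claim that $A(x)\le(3x)^{j+1}$ whenever $j\ge0$ is an integer with $\theta^jx\le k$. This is clear if $x\le k$. Otherwise $j\ge1$, and induction on $j$ gives $A(\theta x)\le(3x)^j$, so that
\[ A(x)\le2x\,(3x)^j+1\le(3x)^{j+1}. \]
As $\theta\le\exp\big(-\frac1{2h+2}\big)$, we may take $j=\lceil(2h+2)\ln n\rceil$ when $x=n$.
\end{proof}

\subsection{Aside: convexity of balls}

Let $B(r)$ be the ball of radius $r$ around $e$. The pair $(G,S)$ is \emph{minimally almost convex} if, for $r$ large enough, any two elements of length $r$ at distance at most $2$ are joined inside $B(r)$ by a path of length less than $2r$; see \cite{Kapovich,EH}. We can save a definite fraction of $2r$.

\begin{thm}\label{thm:MAC}
Suppose that $\Geo(G,S)$ has height at most $h$, and let $r\ge4h+3$. Any two elements $g,g'$ of length $r$ at distance at most $2$ are joined inside $B(r)$ by a path of length at most $\big(2-\frac1{h+1}\big)r$.
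\end{thm}
\begin{proof}
We may assume that $g'=gst$ with $s,t\in S$ and $\norm{gs}=r+1$, since otherwise a path of length at most $2$ will do. Let $\gamma,\gamma'$ be geodesics for $g,g'$. The relation
\[ w=(\gamma s)\,(t\gamma'^{-1}) \]
has length $2r+2\ge k$, and its two halves are geodesic. Lemma \ref{lem:scale} provides a non-geodesic factor, which cannot lie within one half. It is therefore of the form $w[r+1-a,\,r+1+b]$ with
\[ a,b\ge1\qquad\text{and}\qquad2(a+b)\le\theta(2r+2). \]
This factor runs from a vertex $x$ of $\gamma$ with $\norm x=r+1-a$ to a vertex $y$ of $\gamma'$ with $\norm y=r+1-b$. A geodesic from $x$ to $y$ has length at most $a+b-1$. Each of its vertices $z$ satisfies
\[ 2\norm z\le\norm x+\norm y+(a+b-1)=2r+1, \]
so this geodesic lies in $B(r)$. Follow $\gamma$ back from $g$ to $x$, then this geodesic, then $\gamma'$ from $y$ to $g'$. The resulting path lies in $B(r)$ and has length at most
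\[ (a-1)+(a+b-1)+(b-1)\le\theta(2r+2)-3\le2\theta r. \qedhere \]
\end{proof}

\section{Groups with infinitely many cone types}

We now combine these results with known presentations and Dehn functions. First, Theorem \ref{thm:fp} gives

\begin{co}\label{co:notfp}
Let $G$ be finitely generated and not finitely presented. For every finite symmetric generating set $S$ and every ordering of $S$, neither $\Geo(G,S)$ nor $\SLex(G,S)$ is regular. This applies to
\begin{enumerate}[leftmargin=8mm,label={\normalfont(\alph*)}]
\item finitely generated wreath products $L\wr Q$ with $L$ non-trivial and $Q$ infinite;
\item the kernel of the morphism $F_2\times F_2\to\Z$ sending the four standard generators to $1$.
\end{enumerate}
\end{co}
\begin{proof}
The first assertion is Theorem \ref{thm:fp}. The groups in (a) are not finitely presented by \cite{Baumslag}. The group in (b) is finitely generated and not finitely presented by \cite{BesB}.
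\end{proof}

Theorem \ref{thm:Dehn} reaches finitely presented groups as well.

\begin{co}\label{co:exp}
A finitely presented group whose Dehn function is at least exponential has infinitely many cone types for every finite symmetric generating set. This applies to
\begin{enumerate}[leftmargin=8mm,label={\normalfont(\alph*)}]
\item the Baumslag--Solitar groups $\mathrm{BS}(p,q)$ with $p,q\ne0$ and $\abs p\ne\abs q$;
\item lattices in $\mathrm{Sol}$, and the groups $\Z^d\rtimes_M\Z$ where $M\in\mathrm{GL}_d(\Z)$ has an eigenvalue off the unit circle;
\item the group $\mathrm{SL}_3(\Z)$;
\item the groups $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$ for $n\ge3$.
\end{enumerate}
\end{co}
\begin{proof}
A bound of the form $n^{O(\log n)}$ on the Dehn function survives any change of finite presentation, so the first assertion follows from Theorem \ref{thm:Dehn}. Each of the listed groups has exponential Dehn function: see \cite{Gersten} for (a), \cite{ECHLPT,BG} for (b), \cite{ECHLPT} for (c), and \cite{BV} for (d).
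\end{proof}

\begin{rmk}
Elder and Hermiller \cite{EH} gave a generating set for which Stallings' group is not minimally almost convex. By Theorem \ref{thm:MAC}, this pair has infinitely many cone types.
\end{rmk}

\begin{rmk}
Two points are left open. First, we do not know whether $n^{O(\log n)}$ can be replaced by a polynomial in Theorem \ref{thm:Dehn}. Second, the proof of Theorem \ref{thm:fp} uses that the language consists of the minimal words for a length order. It does not cover an arbitrary regular language of geodesic representatives, nor the $\mathbb N G$-rational complete growth series studied in \cite{BB}.
\end{rmk}

\end{document}
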